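\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Fillvol}{\operatorname{Fillvol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\wlim}{\hbox{$\omega$-$\lim$ }}

\title{Linear filling of spheres in CAT(0) spaces\\of asymptotic rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that every CAT(0) space of asymptotic rank at most two satisfies
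a linear isoperimetric inequality for fillings of Lipschitz $2$-spheres
by balls. No local compactness, group action or covering hypothesis is
needed. For surfaces of genus $g$ the constant grows at most like
$\log g$, and integral $2$-cycles of mass $v$ have fillings of mass
$O(v\log v)$. Both rates are optimal. The analogous statement for
spheres fails in every higher rank.
\end{abstract}

\noindent{\bf 1. Introduction}
\medskip

\noindent Gromov conjectured that the filling functions of a locally
compact cocompact CAT(0) space become linear once the dimension reaches
the asymptotic rank \cite[\S6.B$_2$]{Gromov}. In rank one the space is
hyperbolic, and loops bound discs of linear area without any compactness
assumption. We prove the corresponding statement for spheres in rank two
and determine the effect of adding handles.

Let $f\colon\Sigma\to X$ be a Lipschitz map from a closed, connected,
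oriented surface. We denote by $\Fill(f)$ the infimal volume of a
Lipschitz extension of $f$ to a handlebody with boundary $\Sigma$.
If $\Sigma$ is a sphere, the handlebody is a ball. For an integral
$2$-cycle $T$ in the sense of \cite{AK}, let $\M(T)$ be its mass and
$\Fillvol_X(T)$ the infimal mass of an integral current with boundary
$T$. The filling function $\mathrm{FV}_3^X(v)$ is the supremum of
$\Fillvol_X(T)$ over the $2$-cycles with $\M(T)\le v$.

Suppose that $X$ is CAT(0) and has asymptotic rank at most two. Wenger
\cite{Wenger2011} showed that $\mathrm{FV}_3^X(v)=o(v^{3/2})$. For locally
compact $X$, Goldhirsch--Lang \cite{GL} obtained a linear bound for cycles
of controlled density, and Dru\c{t}u--Lang--Papasoglu--Stadler
\cite[Theorem~A and Corollary~B]{DLPS} proved that
$\Fill(f)\le C_{g,\delta}\area(f)^{1+\delta}$ for surfaces of genus $g$
and all $\delta>0$. The latter authors proved a linear bound for minimal
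tetrahedra and left it open for general spheres. If $X$ has finite
asymptotic Nagata dimension, then $\mathrm{FV}_3^X$ is linear by a theorem
of Peteranderl \cite{Peteranderl}, which improves the almost linear bound
of Lang--Stadler--Urech \cite{LSU}. Without this hypothesis, Stadler
\cite{Stadler} found a space of asymptotic rank two which contains
surfaces of arbitrarily large genus $g$, with area comparable to $g$ and
filling volume comparable to $g\log g$. Our main result says that genus
is the only obstruction to linear filling, and that Stadler's example is
extremal.

\begin{theorem}\label{thm:main}
Let $X$ be a CAT(0) space of asymptotic rank at most two. There is a
constant $C$ such that every Lipschitz map $f$ of area $A$ from a closed,
connected, oriented surface of genus $g$ to $X$ satisfies
\[
 \Fill(f)\le C\,A\,\log\bigl(2+\min\{g,A\}\bigr).
\]
In particular, $\Fill(f)\le C\area(f)$ for every Lipschitz map
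$f\colon S^2\to X$.
\end{theorem}

\begin{theorem}\label{thm:currents}
For every CAT(0) space $X$ of asymptotic rank at most two there is a
constant $C$ such that $\mathrm{FV}_3^X(v)\le Cv\log(2+v)$ for all $v\ge0$.
\end{theorem}

By \cite[Theorem~A]{DLPS}, the hypothesis of the next statement forces
the asymptotic rank to be at most two. So the isoperimetric gap found
there extends all the way to the linear inequality.

\begin{corollary}
Let $X$ be a locally compact CAT(0) space and $\kappa<1/(6\sqrt\pi)$.
If $\Fill(f)\le\kappa\area(f)^{3/2}$ for all Lipschitz $2$-spheres $f$
of sufficiently large area, then there is a constant $C$ such that
$\Fill(f)\le C\area(f)$ for all Lipschitz $2$-spheres.
\end{corollary}

We fill a surface by repeatedly pushing its outermost part towards a base
point, as one does in hyperbolic spaces. The new ingredient is
Proposition~\ref{prop:loops}: in rank two, a loop bounds a disc of linear
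area once it has been pushed inwards by a fixed multiple of its diameter.
Its proof is a bootstrap in the spirit of Gromov's passage from
subquadratic to linear Dehn functions \cite{GromovHyp}. We combine it
with the random partitions of Klein--Plotkin--Rao \cite{KPR} and
Lee--Sidiropoulos \cite{LeeS}, which cut a surface into pieces with short
boundary. After the push, most outer pieces can be replaced by discs of
at most half their area. Such replacements do not increase the genus, so
they can be repeated with the same constants. Only the surface is ever
partitioned, which is why no covering property of $X$ is needed.
\medskip

\noindent{\bf 2. Triangulated surfaces}\par\nopagebreak
\medskip

\noindent CAT(0) spaces are complete, and we refer to \cite[\S II.2]{BH}
for their convexity properties. Manifolds are compact, oriented and
piecewise linear. They may be disconnected. The genus of a surface is the
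largest genus of a component, and $\Fill$ is summed over components. The
letter $c$ denotes absolute constants which may change from line to line.
In this section $X$ is an arbitrary CAT(0) space.

A Lipschitz map $f$ from a domain in $\R^n$ to $X$ has a metric
differential at almost every point $x$ \cite[Theorem~2]{Kirchheim}. This
is a seminorm $\md_xf$ such that
\begin{equation}\label{eq:md}
 d(f(y),f(z))=\md_xf(y-z)+o(|y-x|+|z-x|).
\end{equation}
It inherits the CAT(0) quadrilateral inequality and hence comes from a
positive semidefinite quadratic form. Area and volume are the integrals
of its Jacobian. By convexity, a Lipschitz sphere of area $a$ in a ball of
radius $t$ bounds a geodesic cone of volume at most $cta$.

Let $P$ be an equilateral triangle and $f\colon P\to X$ a Lipschitz map.
Divide $P$ into $N^2$ equilateral triangles. For each of them, form the
Euclidean comparison triangle of the images of its vertices, and let
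$a_N(f)$ be the sum of the areas of these comparison triangles. Then
\begin{equation}\label{eq:approx}
 \lim_{N\to\infty}a_N(f)=\area(f).
\end{equation}
Indeed, consider the function on $P$ whose value on a small triangle is
the comparison area divided by the area of that triangle. It is bounded
independently of $N$, and by \eqref{eq:md} it converges almost everywhere
to the Jacobian of $f$.

Fix $h\in(0,1]$. No constant below will depend on $h$. An
{\em $h$-loop} $\gamma$ is a cyclic sequence of $n\ge1$ points of $X$ in
which consecutive points have distance at most $h$. Its {\em length} is
$|\gamma|=nh$. An {\em $h$-surface} is a surface $S$ obtained from
finitely many triangles by gluing some of their sides in pairs, together
with a map from its vertices to $X$ which sends the endpoints of each
side to points at distance at most $h$. The triangulation need not be
simplicial. The {\em area} $|S|$ is $h^2$ times the number of triangles.
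The boundary $\partial S$ is a family of $h$-loops, of total length
$|\partial S|$. Positions and diameters always refer to the images of the
vertices. A $1$-Lipschitz map takes $h$-loops and $h$-surfaces to objects
of the same kind, with the same length or area.

Let $\alpha(\gamma)$ be the least area of an $h$-disc with boundary
$\gamma$. For a family of loops we take the sum. If $\gamma$ lies in a
closed convex set, then nearest point projection yields a least area disc
in that set. If a graph divides a disc into cells, and its vertices are
mapped to $X$ so that adjacent ones have distance at most $h$, then the
value of $\alpha$ on the outer boundary is at most the sum of its values
on the cell boundaries. To {\em subdivide} a geodesic of length $\ell$
means to cut it into $\lfloor\ell/h\rfloor+1$ equal parts.

\begin{lemma}\label{lem:quadratic}
Every $h$-loop satisfies $\alpha(\gamma)\le4|\gamma|^2$. If $\gamma$ is
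obtained by subdividing the sides of a geodesic triangle with longest
side $\ell$ and comparison area $a$, then
$\alpha(\gamma)\le c(a+\ell h+h^2)$.
\end{lemma}
\begin{proof}
Let $\gamma=(x_1,\dots,x_n)$. Cut each geodesic from $x_1$ to $x_i$ into
$n$ equal parts and join corresponding points on consecutive geodesics.
By convexity, this gives a polar grid of $n^2$ cells bounded by $h$-loops
with three or four edges. For an $h$-loop $(p,q,p',q')$, the midpoint of
$p$ and $p'$ is within distance $h$ of all four points. So four triangles
suffice for each cell.

For the second claim we may assume $\ell>0$. Let $w=2a/\ell\le\ell$ be
the height of the comparison triangle over its longest side, and put
$u=w+h$. Cut the comparison triangle perpendicularly to this side into at
most $\ell/u+1$ strips of width at most $u$. The endpoints of each cut
correspond to points at distance at most $w$ in $X$. Move these points to
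the preceding subdivision points and join them by a subdivided geodesic.
This divides $\gamma$ into at most $\ell/u+1$ loops of length at most
$cu$. The first claim now gives $\alpha(\gamma)\le c(\ell u+u^2)$.
\end{proof}

An $h$-surface $S$ defines a Lipschitz map $f_S\colon S\to X$. Regard each
triangle as a unit equilateral triangle, map its sides to constant speed
geodesics, and cone these off from the circumcenter of the three vertex
images. On each triangle, $f_S$ is $ch$-Lipschitz and stays within
distance $h$ of each vertex. For closed $S$ we put $\Fill(S)=\Fill(f_S)$.

A {\em piece} of $S$ is a nonempty set $U$ of its triangles. We regard $U$
as an $h$-surface by gluing these triangles along the sides which they
share in $S$. The natural map $U\to S$ is injective, except that it may
identify boundary vertices. We {\em replace $U$ by discs} by deleting its
triangles and gluing in one $h$-disc for each loop of $\partial U$. The
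result $S'$ is an $h$-surface with the same boundary as $S$. Its genus is
at most that of $S$, since removing a small open disc from each new disc
leaves a surface which embeds in $S$. Pieces having no triangle in common
with $U$ are not affected.

\begin{lemma}\label{lem:moves}
Let $S$ and $S'$ be closed $h$-surfaces and let $t\ge h$.
\begin{enumerate}
\item[(i)] Suppose that $S'$ is obtained by moving the vertices of $S$ by
at most $t$, and that the triangles with a moved vertex have total area
$b$. Then $\Fill(S)\le\Fill(S')+ctb$.
\item[(ii)] Suppose that $S'$ is obtained by replacing a piece $U$ by discs
of total area at most $|U|$, and that $U$ and the discs lie in a ball of
radius $t$. Then $\Fill(S)\le\Fill(S')+ct|U|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the geodesic homotopy from $f_S$ to $f_{S'}$ in case (i). On a
triangle with a moved vertex it is $ch$-Lipschitz in space and
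$3t$-Lipschitz in time, so it has volume at most $ch^2t$ there. On the
other triangles it is stationary. This proves (i).

In case (ii), let $D$ be the union of the discs and $\widehat U$ the closed
$h$-surface obtained by gluing $U$ to $D$. Moving all vertices to the
center of the ball and using (i), we get $\Fill(\widehat U)\le ct|U|$.
Insert collars along $\partial U$ in $S$ and along $\partial D$ in $S'$,
and map them to $X$ through their projections to the boundary loops. This
changes $f_S$ and $f_{S'}$ by homotopies which factor through surfaces and
hence have volume zero. Now $U\subset S$ and $D\subset S'$ are embedded
and have the same complement. Glue fillings of $S'$ and $\widehat U$ along
the two copies of $D$. Handlebodies glued along disjoint boundary discs,
compatibly with their orientations, form a union of handlebodies. Its
boundary is $S$.
\end{proof}

Call a piece $U$ {\em compressible} if $\alpha(\partial U)\le|U|/2$. A
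closed $h$-surface is {\em reduced} if it has no compressible piece of
diameter at most $5$.

\begin{lemma}\label{lem:partition}
There is an absolute constant $\beta\ge1$ with the following property.
Let $S$ be an $h$-surface of genus at most $g$, let $s\ge32$, and put
$\lambda=\log(2+g)$. Then $S$ has a random partition into pieces of
diameter at most $s$ such that any two triangles with a common side are
separated with probability at most $\beta\lambda h/s$. If $S$ is closed
and reduced, the same holds with $\lambda=\log(2+|S|)$.
\end{lemma}
\begin{proof}
Consider the dual graph of $S$, with edges of length one, and put
$\Delta=s/(2h)$. A set of triangles of diameter at most $j$ in this graph
is a piece of diameter at most $(j+1)h$. So it suffices to partition the
graph into sets of diameter at most $\Delta$.

We use the following theorem, due to \cite{KPR} in the planar case and to
\cite{LeeS} in general; see also \cite{AGGNT}. For every $\Delta>0$, the
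vertex set of a finite graph embedded in a surface of genus $g$ has a
random partition into sets of diameter at most $\Delta$ such that each
edge is cut with probability at most $c\log(2+g)/\Delta$. Applied to each
component of the dual graph, it gives the first claim.

Now let $S$ be closed and reduced. We bound the area of balls from below
by the cutting argument of \cite{GromovFill,Wenger2005}. Put
$m=\lceil1/h\rceil$, so that $1\le mh\le2$. Let $U_j$ be the ball of radius
$j$ about a given triangle in the dual graph, and let $n_j$ be its
cardinality. For $j\le m$, the piece $U_j$ has diameter at most $5$, and
$|\partial U_j|\le3h(n_{j+1}-n_j)$. Since $U_j$ is not compressible,
Lemma~\ref{lem:quadratic} gives $36(n_{j+1}-n_j)^2>n_j/2$. Hence
$\sqrt{n_{j+1}}\ge\sqrt{n_j}+1/20$, and $|U_m|\ge1/400$. Choose a maximal
set of triangles with mutual distances greater than $2m$, and call them
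centers. Their number is $N\le400|S|$, and every triangle is within
distance $2m\le\Delta/4$ of a center.

Following \cite{CKR}, choose $\rho\in[\Delta/4,\Delta/2]$ and an order of
the centers, uniformly and independently. Assign each triangle to the
first center within distance $\rho$. Given adjacent triangles
$\sigma,\tau$, list the centers as $z_1,\dots,z_N$ by increasing distance
from $\{\sigma,\tau\}$. Suppose that $\sigma$ and $\tau$ are separated, and
let $z_j$ be the first center in the random order whose $\rho$-ball meets
$\{\sigma,\tau\}$. Then this ball contains exactly one of the two
triangles, and $z_j$ precedes $z_1,\dots,z_{j-1}$. For fixed $j$ these two
events are independent and have probabilities at most $4/\Delta$ and
$1/j$. So $\sigma$ and $\tau$ are separated with probability at most
$4(1+\log N)/\Delta$.
\end{proof}
\medskip

\noindent{\bf 3. Loops in distance spheres}\par\nopagebreak
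\medskip

\noindent From now on $X$ has asymptotic rank at most two. Thus no compact
subset of $\R^3$ of positive measure admits a bi-Lipschitz embedding into
an asymptotic cone of $X$, for any choice of base points and scales
\cite{Wenger2011}. The set where the metric differential of a Lipschitz
map is a norm is a countable union of Borel sets on which the map is
bi-Lipschitz \cite[Lemma~4]{Kirchheim}. Hence a Lipschitz map from a
domain in $\R^3$ to an asymptotic cone of $X$ has a degenerate metric
differential almost everywhere.

Given $o\in X$, let $B_r$ be the closed ball of radius $r$ about $o$, with
$B_r=\{o\}$ for $r\le0$. The nearest point projections
$\pi_r\colon X\to B_r$ are $1$-Lipschitz. They satisfy
$d(\pi_rx,\pi_tx)\le|r-t|$, and $\pi_r\pi_t=\pi_r$ for $r\le t$. In
particular, $\alpha(\pi_r\gamma)$ is nondecreasing in $r$. We say that an
$h$-loop or $h$-surface lies {\em above level $r$} if all its vertices have
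distance at least $r$ from $o$. The constants in this section are
independent of $o$, $r$ and $h$.

\begin{lemma}\label{lem:subquadratic}
For every $\varepsilon>0$ there is $\ell_0$ such that every $h$-loop
$\gamma$ of length $\ell\ge\ell_0$ above level $r$ satisfies
$\alpha(\pi_{r-2\ell}\gamma)\le\varepsilon\ell^2$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $\gamma_n$, with data $o_n,r_n,h_n$
and lengths $\ell_n\to\infty$. A constant $h$-loop of length $\ell$ bounds
a disc of area $h\ell$, so we may assume $r_n>2\ell_n$.

Let $P$ be an equilateral triangle of perimeter one. Parametrize the
geodesic polygon through the vertices of $\gamma_n$ by $\partial P$,
spending equal time on each edge. This parametrization is
$\ell_n$-Lipschitz. Coning from a vertex extends it to a
$c\ell_n$-Lipschitz map $u_n\colon P\to X$ with
$d(o_n,u_n)\ge r_n-\ell_n$. Define
\[
 F_n\colon P\times[1,2]\to X,\qquad
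 F_n(z,t)=\pi_{r_n-t\ell_n}(u_n(z)).
\]
This map is $c\ell_n$-Lipschitz, and $d(o_n,F_n(z,t))=r_n-t\ell_n$.
Rescale $X$ by $1/\ell_n$ and choose base points in the images of the
$F_n$. The ultralimit $F=\wlim F_n$ is a Lipschitz map to an asymptotic
cone, and
\begin{align*}
 d(F(z,t),F(z',t'))&\ge|t-t'|,\\
 d(F(z,2),F(z',2))&\le d(F(z,t),F(z',t)).
\end{align*}
The metric differential of $F$ has a nontrivial kernel almost everywhere.
By the first inequality, this kernel is tangent to $P$. By the second
inequality and Fubini's theorem, the metric differential of
$v=F(\cdot,2)$ is degenerate almost everywhere. So $\area(v)=0$, and
$a_N(v)\to0$ by \eqref{eq:approx}.

Fix $N$ and put $v_n=F_n(\cdot,2)$. Divide $P$ into $N^2$ triangles and
join the $v_n$-images of adjacent vertices by subdivided geodesics. Let
$\gamma_n'$ be the resulting $h_n$-loop along $\partial P$.
Lemma~\ref{lem:quadratic} gives
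\[
 \wlim\ell_n^{-2}\alpha(\gamma_n')\le
 c\,\wlim\ell_n^{-2}a_N(v_n)=c\,a_N(v).
\]
Join each of the $3N$ corners of $\gamma_n'$ by one edge to the vertex of
$\pi_{r_n-2\ell_n}\gamma_n$ which precedes it in the parametrization by
$\partial P$. This divides the annulus between the two loops into $3N$
cells, bounded by $h_n$-loops of length at most $\ell_n/N+4$. Using
Lemma~\ref{lem:quadratic} again, we obtain
\[
 \varepsilon\le\wlim\ell_n^{-2}\alpha(\pi_{r_n-2\ell_n}\gamma_n)
 \le c\,a_N(v)+12/N.
\]
This is false for large $N$.
\end{proof}

\begin{proposition}\label{prop:loops}
There is $K\ge1$, depending only on $X$, such that for all $s\ge1$, every
$h$-loop $\gamma$ of diameter at most $s$ above level $r$ satisfies
\[
 \alpha(\pi_{r-Ks}\gamma)\le K|\gamma|.
\]
\end{proposition}
\begin{proof}
We first note that for such a loop there are $h$-loops $\gamma_i$ above
level $r-s$ with
\begin{equation}\label{eq:chop}
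 |\gamma_i|\le8s,\qquad \sum_i|\gamma_i|\le3|\gamma|,\qquad
 \alpha(\pi_t\gamma)\le\sum_i\alpha(\pi_t\gamma_i)\quad\text{for all }t.
\end{equation}
If $|\gamma|\le8s$, take $\gamma$ itself. Otherwise put
$q=\lceil s/h\rceil$ and divide $\gamma$ into arcs with between $q$ and
$2q$ edges. Join the division points to a fixed vertex of $\gamma$ by
geodesics, each cut into $q$ equal parts. Since $qh\le2s$, the resulting
loops satisfy \eqref{eq:chop}.

Next we fix a scale. Let $\ell_0$ be given by
Lemma~\ref{lem:subquadratic} for $\varepsilon=1/(144\beta)$, and put
$s_0=\max\{32,72\beta\ell_0\}$. By Lemmas~\ref{lem:quadratic}
and~\ref{lem:subquadratic}, a loop $\gamma'$ of length $\ell\le8s_0$ above
level $t-s_0$ satisfies
\[
 \alpha(\pi_{t-17s_0}\gamma')\le\max\{4\ell_0\ell,\varepsilon\ell^2\}
 \le\frac{s_0\ell}{18\beta}.
\]
So by \eqref{eq:chop}, every loop $\gamma'$ of diameter at most $s_0$ above
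level $t$ satisfies
\begin{equation}\label{eq:fixed-scale}
 \alpha(\pi_{t-17s_0}\gamma')\le\frac{s_0}{6\beta}|\gamma'|.
\end{equation}

Now let $D$ be an $h$-disc above level $t$. Its triangles have $3|D|/h^2$
sides in total. By Lemma~\ref{lem:partition} with $g=0$, there is a
partition of $D$ into pieces $U$ of diameter at most $s_0$ such that
\[
 \sum_U|\partial U|\le|\partial D|+3\beta|D|/s_0.
\]
Apply $\pi_{t-17s_0}$ to $D$. Then replace each piece by least area discs
lying within distance $s_0$ of one of its vertices. The new surface has
genus zero and a single boundary circle, so the component containing this
circle is a disc. It lies above level $t-18s_0$. Projecting once more, we
obtain an $h$-disc $D'$ above level $t-18s_0$ with
$\partial D'=\pi_{t-18s_0}\partial D$. By \eqref{eq:fixed-scale},
\begin{equation}\label{eq:halving}
 |D'|\le\tfrac12|D|+s_0|\partial D|.
\end{equation}

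Finally, let $\gamma$ be as in the proposition and consider one of the
loops $\gamma_i$ in \eqref{eq:chop}, of length $\ell\le8s$. It bounds an
$h$-disc of area at most $4\ell^2$ above level $r-9s$. Apply
\eqref{eq:halving} $j=\lceil\ell\rceil\le9s$ times. This gives
\[
 \alpha(\pi_{r-9s-18js_0}\gamma_i)\le2^{-j}\cdot4\ell^2+2s_0\ell
 \le3s_0\ell.
\]
Summing over $i$ proves the proposition with $K=200s_0$.
\end{proof}
\medskip

\noindent{\bf 4. Fillings}\par\nopagebreak
\medskip

\noindent We first prove Theorem~\ref{thm:main} for triangulated surfaces.

\begin{proposition}\label{prop:discrete}
There is a constant $C$, depending only on $X$, such that every closed
$h$-surface $S$ of genus at most $g$ satisfies
$\Fill(S)\le C|S|\log(2+\min\{g,|S|\})$.
\end{proposition}
\begin{proof}
Put $\lambda=\log(2+\min\{g,|S|\})$ and $s=100\beta K\lambda\ge32$. Fix
$o\in X$ and set $r_i=(n-i)(K+1)s$ for $0\le i\le n$, with $n$ so large
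that $S$ lies in $B_{r_0}$.

We modify $S$ by projections and compressions. A {\em compression} of a
surface in $B_r$ replaces a compressible piece $U$ of diameter at most $s$
by least area discs. We choose these discs in the intersection of $B_r$
with the closed $s$-ball about a vertex of $U$. By
Lemma~\ref{lem:moves}(ii), a compression decreases $\Fill$ by at most
$cs|U|$. It decreases the area by at least $|U|/2$, while projections
preserve the area. Hence the areas of all pieces compressed during the
construction add up to at most $2|S|$, and any closed $h$-surface becomes
reduced after finitely many compressions. Neither genus nor area ever
increases, so Lemma~\ref{lem:partition} applies with the above $\lambda$ to
every reduced surface which occurs.

We construct reduced surfaces $S_i$ in $B_{r_i}$ for $0\le i\le n$. Obtain
$S_0$ from $S$ by compressions. Given $S_i$, let $E_i$ be the set of its
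triangles with a vertex at distance exactly $r_i$ from $o$. For $i<n$, let
$M_i$ be the set of its triangles with a vertex outside $B_{r_{i+1}}$.

Let $i<n$ and partition $S_i$ at random into pieces of diameter at most
$s$, as in Lemma~\ref{lem:partition}. Call a piece {\em outer} if it
contains a triangle of $E_i$. An outer piece lies above level
$r_i-s>r_{i+1}$ and is therefore contained in $M_i$. The triangles of
$M_i$ have $3|M_i|/h^2$ sides in total, and each is cut with probability
at most $\beta\lambda h/s$. So we can fix a partition with
\[
 \sum_{U\text{ outer}}|\partial U|\le\frac{3\beta\lambda}{s}|M_i|
 \le\frac{|M_i|}{4K}.
\]
Call an outer piece {\em good} if $|U|\ge2K|\partial U|$. The other outer
pieces have total area at most $|M_i|/2$.

Apply $\pi_{r_{i+1}}$ to $S_i$. By Lemma~\ref{lem:moves}(i), this
decreases $\Fill$ by at most $c(K+1)s|M_i|$. Since $r_{i+1}=(r_i-s)-Ks$,
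Proposition~\ref{prop:loops} shows that every good piece $U$ satisfies
\[
 \alpha(\pi_{r_{i+1}}\partial U)\le K|\partial U|\le|U|/2.
\]
Thus the projected good pieces are compressible. Compress all of them,
and then keep compressing until the surface is reduced. The result is
$S_{i+1}$.

Let $u_i$ be the total area of the pieces compressed in this step. Every
triangle of $E_i$ lies in an outer piece, and every triangle of $M_i$ is
either deleted or becomes a triangle of $E_{i+1}$. Therefore
\[
 |E_i|\le u_i+\tfrac12|M_i|,\qquad |M_i|\le u_i+|E_{i+1}|.
\]
The surface $S_n$ lies in $\{o\}$ and is reduced, so it is empty. In
particular $E_n=\emptyset$. Summing the two inequalities over $i<n$ gives
\[
 \sum_i|M_i|\le4\sum_iu_i\le8|S|.
\]
Adding the costs of all compressions and projections, we conclude that
\[
 \Fill(S)\le2cs|S|+8c(K+1)s|S|\le C\lambda|S|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
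Triangulate the domain $\Sigma$ of $f$ by $m$ unit equilateral triangles,
and let $L\ge1$ be a Lipschitz constant for $f$. Divide each triangle into
$N^2$ small ones and put $h=N^{-2}$. Join the images of adjacent vertices
by subdivided geodesics. Fill each of the resulting geodesic triangles by
a least area $h$-disc within distance $L/N$ of one of its corners. These
discs form a closed $h$-surface $S_N$, which we identify with $\Sigma$ by
a piecewise linear homeomorphism that is affine on the sides of the small
triangles. By Lemma~\ref{lem:quadratic} and \eqref{eq:approx}, each disc
has area at most $c(L/N)^2$, and
\[
 \limsup_{N\to\infty}|S_N|\le cA.
\]

For a small triangle $\tau$, map the boundary of $\tau\times[0,1]$ to $X$
by $f$ on the bottom, by $f_{S_N}$ on the top, and by the geodesic
homotopy on the sides. This is a Lipschitz sphere of area at most
$c(L/N)^2$ and diameter at most $cL/N$. Coning off all these spheres gives
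a Lipschitz homotopy from $f$ to $f_{S_N}$ of volume at most $cmL^3/N$.
Thus $\Fill(f)\le\Fill(S_N)+cmL^3/N$. Apply
Proposition~\ref{prop:discrete} and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:currents}]
Let $T$ be an integral $2$-cycle and $\varepsilon>0$. By Stadler's
approximation theorem \cite[Theorem~1.2]{StadlerApprox}, there is a
singular Lipschitz $2$-cycle of parametrized area at most
$\M(T)+\varepsilon$ whose current $T'$ satisfies $\M(T-T')<\varepsilon$.
List its simplices with multiplicity and glue them along cancelling
sides. This gives a Lipschitz map of the same area, defined on a closed
oriented surface and inducing $T'$. The current induced by a Lipschitz
map to $X$ has mass at most the volume of the map
\cite[\S2.1]{StadlerApprox}. So Theorem~\ref{thm:main}, applied to each
component, gives
\[
 \Fillvol_X(T')\le C(\M(T)+\varepsilon)\log(2+\M(T)+\varepsilon).
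\]
The Euclidean isoperimetric inequality \cite[Corollary~1.4]{Wenger2005}
gives $\Fillvol_X(T-T')\le c\varepsilon^{3/2}$. Now let $\varepsilon\to0$.
\end{proof}

We finish with optimality. For each $\nu\ge2$, Stadler \cite{Stadler}
constructs a CAT(0) space of asymptotic rank $\nu$ containing closed
connected oriented $\nu$-manifolds $N_n$, whose cycles $T_n$ have filling
volume $\frac{n}{\nu+1}\M(T_n)$. For $\nu=2$, both the genus and the area
of $N_n$ are comparable to $e^{3\pi n/2}$. So the logarithms in
Theorems~\ref{thm:main} and~\ref{thm:currents} cannot be replaced by
functions of smaller order.

For $\nu\ge3$, the cycles $T_n$ are induced by Lipschitz spheres of volume
$\M(T_n)$, by a standard argument; compare \cite{White}. Triangulate $N_n$
and glue its top simplices along a spanning tree of the dual graph. This
gives a ball $B$ and a map $q\colon B\to N_n$ which is injective on the
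interior. The restriction $q|_{\partial B}$ is null-homologous in the
$(\nu-1)$-skeleton. Let $Q$ be the union of this skeleton with the cone
over the $(\nu-2)$-skeleton. It is homotopy equivalent to a wedge of
$(\nu-1)$-spheres. Since $\nu-1\ge2$, the Hurewicz theorem gives a
piecewise linear null-homotopy of $q|_{\partial B}$ in $Q$. Map $Q$ to the
CAT(0) space by geodesic coning. As $\dim Q=\nu-1$, the null-homotopy has
volume zero, and together with $q$ it forms the required sphere.

Hence $\nu$-spheres satisfy a linear filling inequality in every CAT(0)
space of asymptotic rank $\nu\ge1$ if and only if $\nu\le2$. Our argument
does not decide whether $v\log v$ is also the largest possible order of
the filling function for $\nu$-cycles in rank $\nu\ge3$.

\end{document}
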